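\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title[Zeros of two exponential sums]{A power saving in the exponent of Khovanskii's bound for two exponential sums in a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be exponential sums in two complex variables, with $t$ frequencies of norm at most $1$. We prove that $f$ and $g$ have at most $2^{O(t^{3/2}\log^3 t)}$ isolated common zeros in the unit ball. Nothing is assumed about the coefficients, the spacing of the frequencies or the conditioning of the zeros. As a consequence, the same bound holds for the non-degenerate positive solutions of two polynomial equations in two unknowns with $t$ monomials, of any degree, in a region where the ratios of the monomials vary by a bounded factor. The best bound previously known for either problem is $2^{O(t^2)}$.
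\end{abstract}

\maketitle

\section{Introduction}

A central problem of the theory of fewnomials is to find how the number of solutions of a system of equations depends on its number $t$ of terms. In one variable the dependence is linear. For positive roots this is Descartes' rule, and for the complex zeros of an exponential sum in a disc it is a theorem of Tijdeman \cite{Tij}.

In several variables, the first bounds were proved by Khovanskii \cite{Kh}. They apply to the positive solutions of sparse polynomial systems, and to the complex zeros of exponential sums in a bounded region. They have the form $2^{O(t^2)}$, already for two variables. The proof removes the exponentials one at a time by Rolle's theorem, and each removal doubles a degree, which accounts for the square. The real bound was sharpened by Bihan and Sottile \cite{BS}, but the exponent remained quadratic, as it does in the recent treatment \cite{LN}. The known examples have far fewer solutions; see \cite{Bi}.

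For two equations in two unknowns, better bounds are known when one equation is a trinomial \cite{LRW,KPT}. Without such a restriction, Gabrielov's bound \cite{Ga} for the multiplicity of a single solution also has a quadratic exponent; see \cite{KS,Mo} for special cases. The main obstacle to a proof by function theory is that the two curves may be arbitrarily close to having a common component. The infinitesimal form of this difficulty was studied, for Noetherian functions, by Binyamini and Novikov \cite{BN}.

Our goal is to lower the power of $t$ in the exponent for \emph{arbitrary} pairs of exponential sums in a ball. As far as we know, this has not been done before.

\begin{definition}
Let $a_j=(\alpha_j,\beta_j)\in\C^2$ for $1\le j\le t$. An \emph{exponential sum} with \emph{frequencies} $a=(a_1,\dots,a_t)$ is a function
\[
f(z)=\sum_{j=1}^t c_je^{a_j\cdot z},\qquad z=(x,y)\in\C^2,\quad a_j\cdot z=\alpha_jx+\beta_jy,\quad c_j\in\C .
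\]
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $f,g$ be exponential sums with the same $t\ge2$ frequencies, each of norm at most $1$. Let $Z$ be the number of their isolated common zeros in the open unit ball of $\C^2$, counted with multiplicities.
\begin{enumerate}
\item[a)] We have $Z\le 2^{O(t^{3/2}\log^3t)}$.
\item[b)] If the frequencies occurring in $f$ lie on an algebraic curve of degree $q\ge1$, then $Z\le 2^{O(qt\log^3t)}$.
\end{enumerate}
\end{theorem}

For example, b) gives $2^{O(t\log^3t)}$ when $f$ satisfies the Helmholtz equation.

\begin{corollary}\label{cor}
\leavevmode
\begin{enumerate}
\item[a)] Two exponential sums with $t$ frequencies of norm at most $\Omega$ have at most $(1+r\Omega)^4\,2^{O(t^{3/2}\log^3t)}$ isolated common zeros in any ball of radius $r$.
\item[b)] Let $m_1,\dots,m_t$ be monomials in two variables, with real exponents and positive coefficients, and let $H\ge1$. Two real linear combinations of them have at most $H^2\,2^{O(t^{3/2}\log^3t)}$ non-degenerate positive common zeros at which all the ratios $m_i/m_j$ are at most $e^H$.
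\end{enumerate}
\end{corollary}

\begin{remark}
In b) the ratios may be as large as $\exp(2^{t^{3/2}})$ without changing the form of the bound. We do not, however, remove the dependence on $H$, so the count in the whole positive quadrant is not improved here. The proof is also specific to two variables.
\end{remark}

\section{Outline}

By Jensen's formula, it is enough to prove a Harnack inequality: a bound for the variation of $\log|g|$ along a branch $y(x)$ of the curve $f=0$, away from finitely many points. This is easy unless $g$ is extremely small on the branch.

To treat that case, we let all the coefficients and frequencies vary, and apply a maximum principle in the space of parameters. An effective \L ojasiewicz gradient inequality gives a very short vector in this space, along which a few Taylor coefficients of $g$ on the branch are merely rescaled. To pass from these coefficients to the whole function, we need a Harnack inequality for the first variation of $g$, that one needs the second variation, and so on. Each inequality is used only on a very small disc, and so enters the preceding one through a square root. After $O(\log t)$ rounds Khovanskii's bound is good enough.

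The branch itself must survive the variation. We control it by nearby branches of the curves $\partial_y^kf=0$. This leads to an induction on the number of sheets of $f=0$ which are close together, and each step costs a factor $2^{O(t\log^3t)}$. Finally, $f$ satisfies a linear partial differential equation of order about $\sqrt{2t}$. This prevents more than that number of sheets from gathering along a branch which is not straight, so the induction has $O(\sqrt t)$ steps.

Several ingredients are classical. Estimating a constant through its semi-algebraic definition over $\mathbb Q$ is an idea used by Binyamini, Novikov and Yakovenko \cite{BNY}. Wronskians are used as by P\'olya \cite{Po}, and the last step is a quantitative form of uniqueness in the non-characteristic Cauchy problem.

Section \ref{sec:prelim} collects estimates in one variable, and Section \ref{sec:branches} defines the quantities to be bounded. The maximum principle is applied in Section \ref{sec:special}, and the induction is completed in Section \ref{sec:general}. Theorem \ref{main} is proved in Section \ref{sec:main}. The proof of the gradient inequality is postponed to Section \ref{sec:app}.

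\section{Estimates in one variable}\label{sec:prelim}

\begin{notation}
By adding terms with coefficient zero, we assume that $t$ is larger than a suitable absolute constant. The letter $C$ and the symbol $O$ stand for absolute constants. We set
\[
K=2^{t^3},\qquad \B=\{|x|<10,\ |y|<10\},\qquad \|f\|=\sup_\B|f|,\qquad f_i=\partial_y^if .
\]
All frequencies satisfy $|\alpha_j|,|\beta_j|\le20$. The open disc with center $x$ and radius $r$ is $\D(x,r)$.
\end{notation}

\begin{lemma}\label{ode}
Let $\prod_{j=1}^n(\partial-b_j)\phi=0$, where $|b_j|\le b$, and let $M=\max_{i<n}|\phi^{(i)}(0)|$. Then $|\phi(u)|\le(1+b)^ne^{(1+b)|u|}M$. If $2nb\le1$, then $|\phi^{(i)}(0)|\le2nbM$ for all $i\ge n$.
\end{lemma}

\begin{proof}
The functions $\psi_i=\prod_{j\le i}(\partial-b_j)\phi$ satisfy $\psi_i'=b_{i+1}\psi_i+\psi_{i+1}$, so Gronwall's inequality gives the first claim. The second follows by induction from the equation, since $(1+b)^n-1\le2nb$.
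\end{proof}

Together with Cauchy's estimates, this shows that an exponential sum $F$ satisfies
\begin{equation}\label{shift}
\|F_i\|\le K\|F\|,\qquad \max_{l<t}|\eta^lF_l(x,\tilde y)|\le K\max_{l<t}|\eta^lF_l(x,y)|
\end{equation}
for $i\le3t$, $0<|\eta|\le1$ and $|\tilde y-y|\le20|\eta|$.

\begin{definition}
Suppose that $F(x,\cdot)\not\equiv0$. The \emph{critical radii} of $F$ at $z=(x,y)$ are the numbers $|F_i(z)/F_l(z)|^{1/(l-i)}$ with $0\le i<l<t$ and $F_i(z)F_l(z)\ne0$. A number $\eta\in(0,K^{-2}]$ is a \emph{good radius} if it is not within a factor $K$ of a critical radius.
\end{definition}

There are fewer than $t^2/2$ critical radii, so every interval $[r,K^{t^2}r]\subset(0,K^{-2}]$ contains a good radius.

\begin{lemma}\label{good}
If $\eta$ is a good radius of $F$ at $z$, there is an index $m<t$ such that $|F_i(z)|\eta^i\le K^{-1}|F_m(z)|\eta^m$ for all $i\ne m$. Moreover:
\begin{enumerate}
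\item[a)] $F(x,\cdot)$ has no zero at distance $\eta$ from $y$. The same is true at every point where the numbers $|F_i|$, $i<t$, are within a factor $2$ of their values at $z$.
\item[b)] If $m\ge1$, then $F_{m-1}(x,\cdot)$ has a zero $\tilde y$ with $|\tilde y-y|<\eta$. At $(x,\tilde y)$ we have $|F_m|\ge|F_m(z)|/2$, and $|F_i|\eta^i\le2|F_m(z)|\eta^m$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows from the definition for $i<t$, and from Lemma \ref{ode} for $i\ge t$. Taylor's formula then gives a), because $K$ is much larger than $t!$. It also gives the inequalities in b), and shows that $F_{m-1}(x,y+\eta u)=\eta F_m(z)(u+O(1/K))$ for $|u|\le1$. Rouch\'e's theorem provides $\tilde y$.
\end{proof}

For $\mathbf b,\mathbf v\in\C^t$, let $\phi_{\mathbf b,\mathbf v}$ be the solution of $\prod_j(\partial-\mathbf b_j)\phi=0$ with $(\phi^{(l)}(0))_{l<t}=\mathbf v$. It is an entire function of all its arguments.

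\begin{lemma}\label{root}
Let $R\ge K$, $|\mathbf b|_\infty\le20$ and $|\mathbf v|_\infty\le R^2$. Let $u_0$ be a zero of $\phi=\phi_{\mathbf b,\mathbf v}$ with $|u_0|\le3$ and $|\phi'(u_0)|\ge R^{-2}$. For all parameters in the polydisc of radius $R^{-20}$ about $(\mathbf b,\mathbf v)$, there is a unique zero $\Upsilon$ in $\D(u_0,R^{-8})$. It is holomorphic in the parameters, and the derivatives of order less than $t$ at $\Upsilon$ are within $R^{-4}$ of those of $\phi$ at $u_0$.
\end{lemma}

\begin{proof}
For $|u|\le4$, the derivatives in $u$ of order at most $t$, and their first derivatives in the parameters, are at most $R^3$ by Lemma \ref{ode}. On the circle $|u-u_0|=R^{-8}$ we have $|\phi|\ge R^{-10}-R^{-13}$, and the perturbation is at most $2tR^{-17}$. Apply Rouch\'e's theorem.
\end{proof}

Khovanskii's theorem serves as an a priori estimate.

\begin{lemma}\label{khov}
Let $P_1\not\equiv0$ and $P_2$ be polynomials of degree at most $2^t$ in $x$, $y$ and the $e^{a_j\cdot z}$. Then $P_2$ has at most $K$ zeros on the union of those irreducible components of $\{P_1=0\}\cap\B$ on which it is not identically zero.
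\end{lemma}

\begin{proof}
Each of finitely many such zeros gives a nearby non-degenerate solution of $P_1=\varepsilon_1$, $P_2=\varepsilon_2$, if we choose first $\varepsilon_2$ and then $\varepsilon_1$ small and generic. The real and imaginary parts of these equations are polynomials of degree $O(2^t)$ in four real variables, $t$ real exponentials, and the sines and cosines of the $t$ forms $\operatorname{Im}(a_j\cdot z)/400$. These forms are at most $1$ in absolute value on $\B$. By \cite[\S1.4]{Kh}, such a system of degree $D$ has at most $2^{O(t^2)}(D+t)^{O(t)}$ non-degenerate solutions at which the forms lie in $(-\pi/2,\pi/2)$. This is at most $K$.
\end{proof}

We also use the following inequality \cite[Theorem 5.1]{Ha}. If $\phi$ is holomorphic and zero-free on $\D(x,r)$, and is constant or takes each value at most $K$ times, then
\begin{equation}\label{hay}
|\phi'(x)|\le4K|\phi(x)|/r .
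\end{equation}
In particular $|\phi|$ varies by a factor at most $2$ on $\D(x,r/K^2)$.

\begin{lemma}\label{line}
Let $f$ be an exponential sum, $\ell$ a complex line, and $D\subset\ell\cap\B$ a disc with center $z$ and radius $r\le1/t$. Then $\sup_{\ell\cap\B}|f|\le r^{-3t}\sup_D|f|$. If $f$ has no zero on $D$, then $|f(z)|\ge(r/K^3)^{3t}\sup_{\ell\cap\B}|f|$.
\end{lemma}

\begin{proof}
The first claim follows from Cauchy's estimates and Lemma \ref{ode}. For the second, apply the first with radius $r/K^2$, and use Lemma \ref{khov} and \eqref{hay}.
\end{proof}

\section{Branches and their variations}\label{sec:branches}

\subsection{Tubes}

\begin{definition}
Let $0<d\le1/K$. A \emph{$d$-path} is a map $\omega:[0,1]\to\C$ with Lipschitz constant at most $1/d$, such that every disc $\D(\omega(\tau),d)$ lies in $\D(0,3)$. A function on the \emph{tube} $T(\omega,d)$ is an analytic continuation along $\omega$ whose germ at each $\tau$ is holomorphic on $\D(\omega(\tau),d)$.

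A \emph{branch} of $f$ is a function $y$ on a tube with $|y|<3$, $f(x,y(x))=0$ and $f_1(x,y(x))\ne0$. A function on the tube is \emph{tame} if it is the restriction to the branch of $P/f_1^n$, where $P$ is as in Lemma \ref{khov} and $n\le2^t$.
\end{definition}

A non-constant tame function takes a given value over at most $K$ points $x$, so \eqref{hay} applies to it. Differentiation along a branch raises $n$ and the degree of $P$ by at most $2$.

\begin{lemma}\label{detour}
Let $\Sigma\subset\C$ have at most $K^2$ elements. Any two points of $T(\omega,3d/4)$ at distance at least $K^{-7}d$ from $\Sigma$ are joined by a $K^{-10}d$-path whose tube runs inside $T(\omega,d)$ and avoids $\Sigma$.
\end{lemma}

\begin{proof}
By merging overlapping discs, cover the $2K^{-10}d$-neighborhood of $\Sigma$ by disjoint closed discs with sum of radii at most $2K^{-8}d$. The two points are outside these discs. Join them by a polygon which follows $\omega$, and replace each passage through a disc by the shorter boundary arc. The length is $O(1/d)$.
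\end{proof}

Every disc of radius $d/K^2$ contains a point at distance at least $K^{-7}d$ from $\Sigma$. Every annulus of width $d/20$ contains a concentric circle with the same property.

\begin{lemma}\label{growth}
Let $\phi\not\equiv0$ be tame on $T(\omega,d)$. Suppose that $\log|\phi|$ changes by at most $G$ between the ends of any $K^{-10}d$-path whose tube runs inside $T(\omega,d)$ and contains no zero of $\phi$. Then for $x$ in $T(\omega,d/2)$ and $0<r\le d/20$,
\[
\sup_{T(\omega,d/2)}|\phi|\le(d/r)^{2G}\sup_{\D(x,r)}|\phi| .
\]
The hypothesis always holds with $G=K^{22}d^{-2}$.
\end{lemma}

\begin{proof}
Choose circles about $x$ with radii in $[d/20,d/10]$ and $[d/5,d/4]$, and a circle about each $\omega(\tau)$ with radius in $[d/2,2d/3]$, all at distance at least $K^{-7}d$ from the zeros. By Lemma \ref{detour}, $\log|\phi|$ varies by at most $G$ on their union. The maximum principle and the three circles theorem give the inequality. The last claim follows from \eqref{hay}.
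\end{proof}

\begin{lemma}\label{wronski}
Let $N=t^{O(1)}$ and $\rho\le1$. Consider at most $t^2$ vector spaces of holomorphic functions on $\D(x_0,\rho)$, each of dimension at most $N$. Suppose that all Wronskians of linearly independent elements of any one space are tame. Then there is $x^*\in\D(x_0,\rho/4)$ such that every element $\phi$ of every space satisfies
\[
\sup_{\D(x^*,\rho/K^3)}|\phi|\le N^{CN}\max_{i<N}|\phi^{(i)}(x^*)| .
\]
\end{lemma}

\begin{proof}
Choose a basis of each space, and let $W_i$ be the Wronskian of its first $i$ elements, with $W_0=1$. All these Wronskians together have at most $Nt^2K$ zeros. Comparing areas, we find $x^*$ such that $\D(x^*,\rho/K)$ contains none of them. In the variable $u=(x-x^*)K^3/\rho$, the logarithmic derivatives $l_i$ of $W_i/W_{i-1}$ satisfy $|l_i|\le1$ for $|u|\le2$, by \eqref{hay}. A space of dimension $n$ is annihilated by $(\partial_u-l_n)\cdots(\partial_u-l_1)$ \cite{Po}. Gronwall's inequality concludes the proof as in Lemma \ref{ode}.
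\end{proof}

\subsection{Variations}

Write $f=\sum c_je^{a_j\cdot z}$ and $g=\sum b_je^{a_j\cdot z}$. We define functions $H_j(w;z)$ with parameter $w\in\C^{2^j\cdot4t}$ by
\[
H_0(a,b,c;z)=g(z),\qquad H_{j+1}(w,w';z)=f_1\,\partial_{w'}H_j-\partial_yH_j\,\partial_{w'}f .
\]
Here $\partial_{w'}$ is the derivative with respect to $w$ in the direction $w'$, and $f$ depends on $w$ through its first block $(a,b,c)$. Thus $H_{j+1}/f_1$ is the variation of the restriction of $H_j$ to a branch of $f$. Let $\cH_j(f)$ be the set of all $H_j(w;\cdot)$ with the given $a$ and $c$. The following facts are immediate by induction.

\begin{enumerate}
\item[(V1)] $H_j$ is an integer polynomial of degree $O(j+1)$ in $w$, $z$ and the $e^{a_i\cdot z}$, with coefficients at most $2^{O(j^2)}$.
\item[(V2)] $H_j$ is linear and homogeneous in the variables descending from $b$. So, for fixed $w$, the vector space of all $H_{j+1}(w,w';\cdot)$ contains $f_1H_j(w;\cdot)$.
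\item[(V3)] Give weight $0$ to $a$, weight $1$ to $b$ and $c$, and to each coordinate of $w'$ the weight of the corresponding coordinate of $w$ plus one. Then $H_j$ is weighted homogeneous.
\item[(V4)] $H_j(w;z+z^*)=H_j(S_{z^*}w;z)$, where $S_{z^*}$ is the $j$-th iterated tangent map of the automorphism which multiplies $b_i$ and $c_i$ by $e^{a_i\cdot z^*}$.
\end{enumerate}

\begin{definition}
A branch $y$ of $f$ on $T(\omega,d)$ has \emph{type} $(q,d)$ if $|\alpha_j|,|\beta_j|\le20-d$, and on the tube
\[
|y|\le3-d,\qquad \max_{1\le i\le q}|f_i(x,y(x))|\ge d\,\|f\| .
\]
Let $G(q,d)$ be the supremum of the absolute change of $\log|h(x,y(x))|$ between the ends of $\omega$. It is taken over all $f$, all branches of $f$ of type $(q,d)$, and all $h\in\cH_0(f)\cup\cH_1(f)$ without zeros on the branch. We put $G(0,d)=0$.
\end{definition}

The number $G(q,d)$ is finite by \eqref{hay}. It is non-decreasing in $q$ and non-increasing in $d$. The next two sections prove the following result.

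\begin{proposition}\label{step}
Let $1\le q<t$, $2^{-t^{15}}\le d\le1/K$ and $d^\flat=2^{-t^6}d$. Then
\[
G(q,d)\le2^{O(t\log^3t)}\Lambda,\qquad\text{where }\ \Lambda=G(q-1,d^\flat)+\log(1/d^\flat).
\]
\end{proposition}

The numbers $q,d,d^\flat,\Lambda$ are fixed until the end of Section \ref{sec:general}.

\section{Harnack inequality in a special case}\label{sec:special}

\begin{definition}
A \emph{tower} for $f$, of width $r$ and constant $R$, consists of an $r$-path $\omega$, integers $0=k_0<\dots<k_s<q$, branches $y_i$ of $F^i=f_{k_i}$ of type $(q-k_i,r)$ on $T(\omega,r)$, and non-zero complex numbers $\zeta_0,\dots,\zeta_{s-1},\epsilon_0,\dots,\epsilon_s$. Writing $\eta_i=\zeta_i\cdots\zeta_{s-1}$ and $\eta_s=1$, we require on the tube that:
\begin{enumerate}
\item[(T1)] $|\zeta_i|\le\frac12-r$ and $|y_i-y_{i+1}|\le(1-r)|\eta_i|$ for $i<s$;
\item[(T2)] $|F^i_1(x,y_i)|\ge|\epsilon_i|/R$ and $|\eta_i^{l-1}F^i_l(x,y_i)|\le R|\epsilon_i|$ for $i\le s$, $1\le l<t$;
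\item[(T3)] $\|f\|\le R|\epsilon_s|$.
\end{enumerate}
\end{definition}

Thus $y_i$ is a well-conditioned root when it is viewed from $y_{i+1}$ at the scale $\eta_i$. There is no lower bound for the scales.

\begin{notation}
Let $J=\lceil16\log_2t\rceil$ and $\Delta_0=2^{C_0t\log^2t}$, where $C_0$ is a sufficiently large absolute constant. For $0\le j\le J+1$ set
\[
\Delta_j=\Delta_0^{2^j},\qquad \lambda_j=\Delta_j^{J+2-j},\qquad d_j=2^{-t^5}K^{-j}d,\qquad R_j=2^je^{t^5\Lambda}.
\]
Note that $\lambda_j\le\lambda_{j+1}$, $\lambda_j^2=\Delta_{j+1}\lambda_{j+1}$, and $K^{-10}d_{J+1}\ge d^\flat$.
\end{notation}

\begin{proposition}\label{special}
Let $0\le j\le J+1$. For every tower of width $d_j$ and constant $R_j$, the restriction $\hat h$ to $y_0$ of any $h\in\cH_j(f)$ satisfies
\[
|\hat h(\omega(1))|\le e^{\Delta_j\lambda_j\Lambda}\sup_{\D(\omega(0),e^{-\lambda_j})}|\hat h| .
\]
\end{proposition}

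The proof uses the following lemma, which is proved in Section \ref{sec:app}.

\begin{lemma}\label{loj}
Let $A$ and $B$ be tuples of at most $\sigma$ rational functions on $\C^N$, where $\sigma\ge N+2$, with a common denominator $Q$. Suppose that $Q$ and the numerators have degree at most $\sigma$ and integer coefficients of absolute value at most $2^\sigma$. There is $\Delta=\sigma^{O(N)}$, $\Delta\ge1$, with the following property. If $M\ge2$, then at every point where $Q\ne0$, $|B|\le M$ and $0<|A|\le e^{-\Delta}$, there is a vector $v\in\C^N$ with
\[
|\partial_vB|\le M^4|A|^{1/\Delta},\qquad |\partial_vA-A|\le|A|^{1+1/\Delta}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{special}]
On tubes of radius at least $d^\flat$, Lemma \ref{growth} holds with $G=2^{t^{16}}$. This proves the case $j=J+1$. We now let $j\le J$ and assume the result for $j+1$. Write $R=R_j$, $\lambda=\lambda_j$, $\rho=e^{-\lambda}$ and $x_0=\omega(0)$. We may assume that $\hat h(\omega(1))\ne0$.

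\medskip\noindent{\bf Step 1: the parameters.}
Multiply $f$ and the $\epsilon_i$ by one constant, and $h$ by another. By (V3), we can arrange that $h=H_j(w;\cdot)/\epsilon$ and $\|h\|=1$, where the coordinates of $w$ other than $a$ have modulus at most $1$. Then $|\epsilon|$ and the $|\epsilon_i|$ are at most $R^2$. We let
\[
\pi=(w,\zeta_0,\dots,\zeta_{s-1},\epsilon_0,\dots,\epsilon_s,\epsilon)\in\C^N,\qquad N=O(2^jt),
\]
vary from its given value $\pi_0$. The coordinates other than $w$ are called the \emph{scalars}, and remain non-zero.

We define a holomorphic map $\cB$, from a neighborhood $\Omega$ of $\pi_0$ to a Hilbert space, and continue the tower over $\Omega$. Each component of $\cB$ is $R^{30}$ times the difference between the values of some quantity at $\pi$ and at $\pi_0$. The set $\Omega$ is defined by requiring each component in turn to have norm less than $2$.

The first three quantities are $\pi$ itself and the functions $f/\epsilon_s$ and $h$, taken in $L^2$ of the bidisc of radius $11$. By (T2), (T3) and Lemma \ref{root}, applied to $F^s(x,\cdot)/\epsilon_s$, the branch $y_s$ then continues on the tube of radius $r_s=d_j/2$.

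Suppose that $y_{i+1}$ has been continued on the tube of radius $r_{i+1}$. The next quantity is
\[
V_i(x)=\bigl(\eta_i^{l-1}F^i_l(x,y_{i+1}(x))/\epsilon_i\bigr)_{0\le l<t},
\]
with the mean square norm over $\tau\in[0,1]$ and $x\in\D(\omega(\tau),r_{i+1}/2)$. This norm controls the supremum on the tube of radius $r_i=r_{i+1}/4$, up to a factor $C/r_i$. At $\pi_0$ we have $|V_i|_\infty\le KR$ by \eqref{shift}. So Lemma \ref{root} continues $y_i$ on that tube, by
\[
y_i=y_{i+1}+\eta_i\Upsilon(\eta_i\beta,V_i),\qquad\beta=(\beta_1,\dots,\beta_t).
\]

At every $\pi\in\Omega$ we obtain a tower of width $d_{j+1}$ and constant $2R$, in which $y_i$ has type $(q-k_i,r_i)$. Indeed, (T1)--(T3) follow from Lemma \ref{root}. The type is preserved because $y_i$ moves by at most $R^{-7}$ and $F^i/\epsilon_s$ by at most $R^{-25}$, while $\|F^i/\epsilon_s\|\ge R^{-2}$ by (T2) for $s$ and \eqref{shift}. Also $\|h\|\le2$ on $\Omega$. By construction, the part of $\Omega$ where $\|\cB\|\le1$ and the moduli of the scalars are at least a given positive number is compact.

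\medskip\noindent{\bf Step 2: a function with a maximum.}
Let $\cA(\pi)$ be the restriction of $\hat h$ to $\D(x_0,\rho)$, with the mean square norm, and let
\[
\Theta(\pi)=\log|\hat h(\omega(1))|-\log\|\cA(\pi)\| .
\]
It suffices to prove that $\Theta(\pi_0)\le\Delta_j\lambda\Lambda$, so assume $\Theta(\pi_0)\ge0$. By Lemma \ref{growth}, $\Theta\le L:=2^{t^{17}}\lambda$ wherever $\cA\ne0$. Let $p$ be the product of the scalars, and put
\[
\Phi=\Theta+\|\cA\|^{1/\Delta}-2L\|\cB\|^2+\varsigma\log(|p|\,\|\cA\|).
\]
Here $\Delta=2^{O(2^jt\log^2t)}$ is the constant of Lemma \ref{loj} for the data of Step 3, which do not depend on the point considered. The number $\varsigma\in(0,1)$ is so small that the last term is at most $1$ on $\Omega$ and at least $-1$ at $\pi_0$.

Where $\Phi\ge\Phi(\pi_0)$, we have $\|\cB\|<1$, and $\|\cA\|$ and all the scalars are bounded away from zero. Hence $\Phi$ attains its maximum at a point $\pi^*\in\Omega$, and it is smooth near $\pi^*$.

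\medskip\noindent{\bf Step 3: a direction which rescales $\cA$.}
We claim that there is $\cL=t^{O(\log t)}\lambda\Lambda$ with the following property. If $\|\cA\|\le e^{-4\Delta\cL}$ at $\pi^*$, then some vector $v$ at $\pi^*$ satisfies
\begin{equation}\label{direction}
\|\partial_v\cB\|\le e^{\cL}\|\cA\|^{1/\Delta},\qquad \|\partial_v\cA-\cA\|\le e^{\cL}\|\cA\|^{1+1/\Delta}.
\end{equation}
Call a factor \emph{harmless} if it is at most $\exp(t^{O(\log t)}\lambda\Lambda)$.

As $v$ ranges over $\C^N$, the functions $\partial_v\cA$ form a vector space, which contains $\cA$ since $\epsilon$ may vary. Each coordinate of each $\partial_vV_i$ gives another space. Choose $x^*$ for all these spaces by Lemma \ref{wronski}, and let $z^*=(x^*,y_0(x^*))$ at $\pi^*$. We keep $z^*$ fixed, and restrict $\pi$ to the hypersurface $f(z^*)=0$. We use $S_{z^*}w$ and the scalars as coordinates. Then the hypersurface is the hyperplane on which the coefficients of $f$ sum to zero, and we eliminate one of them.

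For $i<s$ put
\[
U_i=\bigl(\eta_i^{l-1}F^i_l(x,y_0(x))/\epsilon_i\bigr)_{l<t},\qquad
\tilde U_i=\bigl(\eta_i^{l-1}F^{i+1}_l(x,y_0(x))/\epsilon_{i+1}\bigr)_{l<t}.
\]
Since $|y_0-y_i|$ and $|y_0-y_{i+1}|$ are at most $2|\eta_i|$, and $|\eta_i|\le|\eta_{i+1}|$, the entries are at most $2KR$ on the tube, by (T2) and \eqref{shift}. Lemma \ref{root}, applied to $\tilde U_i$, gives $(y_{i+1}-y_0)/\eta_i=\Upsilon(\eta_i\beta,\tilde U_i)$. Therefore, near $(\pi^*,x^*)$,
\begin{equation}\label{VU}
V_i=\Bigl(\phi^{(l)}_{\eta_i\beta,U_i}\bigl(\Upsilon(\eta_i\beta,\tilde U_i)\bigr)\Bigr)_{l<t}.
\end{equation}

By (V1), the functions $\partial_v(f/\epsilon_s)$ and $\partial_vh$ of $z$ satisfy, in each of $x$ and $y$, a linear differential equation with constant coefficients, of order $n=t^{O(\log t)}$ and with characteristic roots $O(\log t)$.

Let $A$ consist of the derivatives of $\hat h$ at $x^*$ of order less than $N$. Let $B$ consist of:
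\begin{itemize}
\item the coordinates;
\item the derivatives of $f/\epsilon_s$ and $h$ at $z^*$, of order less than $n$ in each variable;
\item the derivatives of all $U_i$ and $\tilde U_i$ at $x^*$, of order less than $N$.
\end{itemize}
By (V4) and implicit differentiation, these are rational functions of the coordinates with integer coefficients. The denominators involve only $f_1(z^*)$ and the scalars. Lemma \ref{loj} applies with $\sigma=t^{O(\log t)}$. By Cauchy's estimates, $|B|$ and $|A|/\|\cA\|$ are harmless, and $A\ne0$ by the choice of $x^*$. Let $v$ be the vector given by the lemma. We check \eqref{direction}, one component at a time.

The estimate for the component $\pi$ holds because the derivative of $S_{-z^*}$ is harmless. The estimates for $f/\epsilon_s$ and $h$ follow from Lemma \ref{ode}, applied in each variable.

Next let $\phi$ be a coordinate of $\partial_vV_i$. The right side of \eqref{VU} is holomorphic and at most $R^4$ on a polydisc of radius $(2R)^{-20}$ in $(\eta_i\beta,U_i,\tilde U_i)$. So, by the chain rule, the derivatives of $\phi$ at $x^*$ of order less than $N$ are at most $|\partial_vB|$ times a harmless factor. By the choice of $x^*$, so is $\phi$ on $\D(x^*,\rho/K^3)$. Now $F^{i+1}_1\phi$ is the restriction to $y_{i+1}$ of an element of $\cH_1(F^{i+1})$. This branch has type $(q-1,r_{i+1})$, and $|F^{i+1}_1|$ varies on it by a factor at most $4R^2$. Lemma \ref{growth}, with $G=\Lambda$, extends the estimate for $\phi$ to the tube of radius $r_{i+1}/2$. The loss is at most $4R^2(K^3/\rho)^{2\Lambda}$, which is harmless.

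Finally let $\phi=f_1\cdot(\partial_v\hat h-\hat h)$ on $y_0$. By (V2), it is the restriction of an element of $\cH_{j+1}(f)$. Assume $\phi\not\equiv0$, and let $\mu(r)=\log\sup_{\D(x^*,r)}|\phi|$, which is convex in $\log r$. Apply the induction hypothesis to the tower at $\pi^*$, restricted to the radii of $\D(x^*,d_{j+1})$. This is allowed since $r_0\ge4d_{j+1}$. It gives
\[
\mu(d_{j+1})-\mu(2\rho)\le\mu(d_{j+1})-\mu(e^{-\lambda_{j+1}})\le\Delta_{j+1}\lambda_{j+1}\Lambda=\lambda^2\Lambda .
\]
As $\log(d_{j+1}/2\rho)\ge\lambda/2$, the slope of $\mu$ with respect to $\log r$ is at most $2\lambda\Lambda$ for $r\le2\rho$. Hence $\mu(2\rho)-\mu(\rho/K^3)\le8\lambda\Lambda\log K$, and the loss in passing from $\D(x^*,\rho/K^3)$ to $\D(x_0,\rho)$ is harmless. On these discs $|f_1|$ varies by a factor at most $2$, by \eqref{hay}. By the choice of $x^*$, the norm $\|\partial_v\cA-\cA\|$ is therefore at most $|\partial_vA-A|$ times a harmless factor. This proves \eqref{direction}.

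\medskip\noindent{\bf Step 4: conclusion.}
We may assume that $e^{\cL}\ge50\Delta^2L$. Suppose that $\|\cA\|\le e^{-4\Delta\cL}$ at $\pi^*$, and apply $\partial_v\bar\partial_v$ to $\Phi$. The functions $\log|\hat h(\omega(1))|$ and $\log|p|$ are pluriharmonic. For $\psi=\log\|\cA\|^2$ we have
\[
|\partial_v\psi|\ge\tfrac12,\qquad 0\le\partial_v\bar\partial_v\psi\le\|\partial_v\cA-\cA\|^2/\|\cA\|^2 .
\]
Since $\|\cA\|^{1/\Delta}=e^{\psi/2\Delta}$, it follows from \eqref{direction} that
\[
\partial_v\bar\partial_v\Phi\ge\frac{\|\cA\|^{1/\Delta}}{16\Delta^2}-(1+2L)e^{2\cL}\|\cA\|^{2/\Delta}>0 .
\]
This is impossible at a maximum. So $\|\cA(\pi^*)\|>e^{-4\Delta\cL}$, and since $\|h\|\le2$,
\[
\Theta(\pi_0)\le\Phi(\pi_0)+1\le\Phi(\pi^*)+1\le4\Delta\cL+5\le\Delta_j\lambda\Lambda
\]
if $C_0$ is large enough.
\end{proof}

\section{Harnack inequality in general}\label{sec:general}

We now construct a tower for an arbitrary branch of $f$ of type $(q,d)$. Let $h\in\cH_0(f)\cup\cH_1(f)$ have no zero on the branch.

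For $k<q$ with $f_k\not\equiv0$, and for $i<2t$, take the zeros of $f_i$ on those components of $\{f_k=0\}\cap\B$ on which $f_i\not\equiv0$. Let $\Sigma$ be the set of their $x$-coordinates, so that $\#\Sigma\le K^2$. Move the ends of the path by at most $d/K^2$, which changes $|h|$ by a factor at most $2$, and apply Lemma \ref{detour}. We obtain a path $\omega$ whose tube of radius $K^{-10}d$ avoids $\Sigma$. On any branch of an $f_k$ over this tube, each $f_i$ is zero-free or identically zero. Moreover, a simple root of $f_k$ stays simple when it is continued within $\B$.

For a branch $y$ of $F=f_k$, put
\[
\delta(y)=\min_{\tau\in[0,1]}\ \min_{2\le l<t}|F_1/F_l|^{1/(l-1)}\in(0,\infty],
\]
where the functions are evaluated at $(\omega(\tau),y(\omega(\tau)))$.

\begin{lemma}\label{next}
Let $y$ be a branch of $F=f_k$ along $\omega$ of type $(q-k,r)$, where $K^8d^\flat\le r\le K^{-10}d$. Suppose that $\delta=\delta(y)<e^{-t^3\Lambda}$. Then there are an integer $n$ with $1\le n<q-k$, and a branch $\tilde y$ of $F_n$ of type $(q-k-n,r/K^8)$, such that on its tube:
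\begin{enumerate}
\item[a)] $|\tilde y-y|\le\delta e^{3t^2\Lambda}$;
\item[b)] for $i<t$, either $F_i(x,\tilde y)\equiv0$ or $\log|F_i(x,\tilde y)|$ varies by at most $2\Lambda$.
\end{enumerate}
Moreover $\delta(\tilde y)\ge\delta e^{-2\Lambda}$ and $\|F_n\|\ge e^{-\Lambda}\|F\|$.
\end{lemma}

\begin{proof}
Normalize $\|F\|=1$, and let the minimum $\delta$ be attained at $\tau^*$. At that point choose a good radius $\eta\in[K\delta,e^\Lambda\delta]$. The index $m$ of Lemma \ref{good} is at least $2$, since $F=0$ and $\eta>\delta$. Put $n=m-1$. The lemma gives a simple root $\tilde y$ of $F_n$ within $\eta$ of $y$, at which
\begin{equation}\label{start}
|F_i|\le2K\eta\quad(i\le n),\qquad |F_{n+l}|\eta^{l-1}\le4|F_{n+1}|\quad(l\ge2).
\end{equation}
Some $|F_i|$ with $i\le q-k$ is at least $r$ at $y$, and hence at least $r/2$ at $\tilde y$. This $i$ exceeds $n$. So $n<q-k$, and $\|F_n\|\ge r/2K\ge e^{-\Lambda}$.

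Let $I$ be the largest interval containing $\tau^*$ along which $\tilde y$ can be continued with
\begin{equation}\label{small}
|\tilde y-y|\le e^{-4\Lambda},\qquad|F_i(x,\tilde y)|\le e^{-4\Lambda}\quad(i\le n).
\end{equation}
For $\tau\in I$, choose a good radius $\eta'\in[2e^{-4\Lambda},e^{-2\Lambda}]$ of $F_n$ at $(\omega(\tau),y)$. By \eqref{hay} and Lemma \ref{good} a), for $x\in\D(\omega(\tau),r/K^2)$ there is no root of $F_n(x,\cdot)$ at distance $\eta'$ from $y(x)$. So $\tilde y$ continues to this disc, and stays within $\eta'$ of $y$. On the concentric disc of radius $r/K^4$, \eqref{hay} gives $|F_i(x,\tilde y)|\le2e^{-4\Lambda}$ for $i\le n$. As before, at each point of this disc some $|F_i(x,\tilde y)|$ with $n<i\le q-k$ is at least $r/2$. Thus $I$ is closed, and $\tilde y$ has type $(q-k-n,r/K^4)$ along $\omega|_I$.

Each $F_i$ belongs to $\cH_0(F_n)$. By the definition of $\Lambda$, for $i<n+t$ either $F_i(x,\tilde y)\equiv0$ or $\log|F_i(x,\tilde y)|$ varies by at most $\Lambda$ along $\omega|_I$. With \eqref{hay}, this gives b) over $I$.

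If $y=\tilde y$ at one point, then $F(x,\tilde y)\equiv0$ and $y\equiv\tilde y$. Otherwise, by Lemma \ref{good} a), $|y-\tilde y|$ is never a good radius of $F$ at $(x,\tilde y)$. By b), the continuous function $\log|y-\tilde y|$ is then confined to a union of fewer than $t^2/2$ intervals of length $5\Lambda$. So it varies by at most $5t^2\Lambda/2$, which gives a) over $I$.

By a), b) and \eqref{start}, the inequalities \eqref{small} are strict on $I$. Hence $I=[0,1]$. Finally \eqref{start} gives $\delta(\tilde y)\ge\eta e^{-2\Lambda}/4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Start with the given branch $y_0$, and apply Lemma \ref{next} as long as possible. We obtain branches $y_0,\dots,y_s$ of derivatives $F^0,\dots,F^s$, where $s<q$, with $\delta(y_s)\ge e^{-t^3\Lambda}$. They have the required types on the tube of radius $d_0=2^{-t^5}d$. Put $\eta_s=1$, and
\[
\eta_i=\delta(y_i)\,e^{(4t^2+4i)\Lambda},\qquad \zeta_i=\eta_i/\eta_{i+1}\qquad(i<s).
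\]
Then (T1) holds.

For $i<s$, let $M_i(z)=\max_{0\le l<t}|\eta_i^{l-1}F^i_l(z)|$, and let $\epsilon_i$ be one of its values on $y_{i+1}$. By Lemma \ref{next} b) and \eqref{shift}, its values on $y_i$ are within a factor $e^{3\Lambda}$ of $\epsilon_i$. By the definition of $\delta$ and \eqref{hay}, we have $|F^i_1|\ge\frac14(\delta(y_i)/\eta_i)^tM_i$ on $y_i$. This gives (T2) with the constant $R_0$.

For $i=s$, take $\epsilon_s=\|f\|$. We have $\|F^s\|\ge e^{-t\Lambda}\|f\|$. The type of $y_s$ and the bound for $\delta(y_s)$ give $|F^s_1|\ge e^{-2t^4\Lambda}\|f\|$ on $y_s$. So (T2) and (T3) hold, by \eqref{shift}.

Now apply Proposition \ref{special} with $j=0$ or $j=1$, to $\omega$ and to its reverse. By \eqref{hay}, the supremum which occurs there is at most twice the value at the center. Since $\Delta_0\lambda_0\le\Delta_1\lambda_1=2^{O(t\log^3t)}$, the proposition follows.
\end{proof}

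Applying Proposition \ref{step} $q$ times, we obtain
\begin{equation}\label{Gq}
G\bigl(q,2^{-t^{14}}\bigr)\le2^{O(qt\log^3t)}\qquad(1\le q<t).
\end{equation}

\section{Main result}\label{sec:main}

We first show that a branch which is not straight has small type in suitable coordinates.

\begin{proposition}\label{curved}
Let $f,g$ have frequencies with $|\alpha_j|,|\beta_j|\le1$. Suppose that those occurring in $f$ lie on a curve of degree $q<t$. Let $r=K^{-11}$, and let $y$ be a branch of $f$ on $T(\omega,r)$ with $|y|\le2$, on which $g$ has no zero. If $|\omega(1)-\omega(0)|\ge1$, then $\log|g(x,y(x))|$ changes by at most $2^{O(qt\log^3t)}$ between the ends of $\omega$.
\end{proposition}

\begin{proof}
If $y$ is affine, this follows from Lemma \ref{line}. Otherwise let $\kappa\in(0,2]$ be the minimum of $\sup_{T(\omega,r/2)}|y-\ell|$ over affine functions $\ell(x)$, and let it be attained by $\ell_0$.

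\medskip\noindent{\bf Step 1: the branch is curved everywhere.}
We claim that for every affine $\ell$, and every disc of radius $K^{-30}$ centered in $T(\omega,r/2)$, the supremum of $|y-\ell|$ on the disc is at least $2^{-t^8}\kappa$.

Suppose not. Consider the zeros, on the part of the graph of $\ell$ in $\B$, of those $f_i$ with $i<t$ which are not identically zero there. About each $\omega(\tau)$ choose a circle of radius in $[r/2,2r/3]$ at distance at least $K^{-7}r$ from these zeros. Apply Lemma \ref{detour}, with $d=K^{-30}$, to paths from a suitable point of the disc to the points of these circles. We get paths at distance at least $K^{-40}$ from the zeros.

Along such a path, as long as $|y-\ell|\le K^{-2}$, each $|f_i(x,\ell(x))|$ is constant up to a factor $2^{t^5}$, by Lemma \ref{line}. Also $|y-\ell|$ is non-zero, because $y$ is not affine, and it is not a good radius of $f$ at $(x,\ell(x))$. As in Lemma \ref{next}, $\log|y-\ell|$ varies by at most $2t^7$. So $|y-\ell|<\kappa/K^3$ on all the circles, and hence on $T(\omega,r/2)$. This contradicts the definition of $\kappa$.

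\medskip\noindent{\bf Step 2: new coordinates.}
Replace the coordinate $y$ by $(y-\ell_0(x))/\kappa$. The slope of $\ell_0$ is at most $8$, so the new frequencies have coordinates at most $9$. Now $|y|\le1$ on $T(\omega,r/2)$. There is a non-zero polynomial $Q$ of degree at most $q$ with $Q(\partial_x,\partial_y)f=0$. Factor each of its non-zero homogeneous parts as
\[
Q_m(\xi_1,\xi_2)=\gamma_m\prod(\mu\xi_1+\nu\xi_2),\qquad\max(|\mu|,|\nu|)=1 .
\]
Choose $(x^\circ,y^\circ)\in\B$ with $|f(x^\circ,y^\circ)|\ge\|f\|/2$, and put $\phi_i(x)=f_i(x,y(x))$.

As in Section \ref{sec:general}, we change the path inside $T(\omega,r/2)$ so that its tube of radius $K^{-22}$ avoids the zeros of $f(\cdot,y^\circ)$, of the functions $\nu-\mu y'$, and of those $\phi_i$, $i<t$, which are not identically zero. Fix $x$ in the tube of radius $K^{-25}$, and let $E=2^{t^{10}}$.

By Step 1 and \eqref{hay}, $|y'(x)-\nu/\mu|\ge2^{-t^8-1}$ when $\mu\ne0$. Also $|y^{(n)}(x)|\le n!K^{25n}$. Treating separately the cases $|\mu|\le K^{-26}$ and $|\mu|>K^{-26}$, we get $|\nu-\mu y'|\ge2^{-2t^8}$. Hence
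\begin{equation}\label{nonchar}
|Q_m(-y',1)|\ge|\gamma_m|/E .
\end{equation}

\medskip\noindent{\bf Step 3: the type.}
Choose $\eta\in[E^{-7t^2},E^{-3}]$ and $m$ such that $|\gamma_m|\eta^{-m}\ge E^3|\gamma_{m'}|\eta^{-m'}$ for all $m'\ne m$. This is possible because each pair of indices excludes an interval of multiplicative length at most $E^6$. Let $M=\max_i|\phi_i(x)|\eta^i$. By Lemma \ref{ode} it is attained at an index $i^*<t$, and $i^*\ge1$. By \eqref{hay} and Lemma \ref{ode}, $|\phi_i|\le2M\eta^{-i}$ on $\D(x,K^{-25})$ for all $i$.

Suppose that $l=i^*-m\ge0$. In the coordinates $x$ and $u=y-y(x)$, the operators $\partial_x$ and $\partial_y$ become $\partial_x-y'\partial_u$ and $\partial_u$. So, on the branch, $Q_n(\partial_x,\partial_y)f_l$ is the sum of $Q_n(-y',1)\phi_{n+l}$ and of a combination of derivatives, of order at most $n$, of the $\phi_i$ with $i<n+l$. By Cauchy's estimates, this combination is at most $|\gamma_n|EM\eta^{1-n-l}$, and the whole sum is at most $|\gamma_n|EM\eta^{-n-l}$.

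Divide the equation $Q(\partial_x,\partial_y)f_l=0$ by $|\gamma_m|M\eta^{-m-l}$. By \eqref{nonchar}, the term $Q_m(-y',1)\phi_{i^*}$ has modulus at least $1/E$. All the other terms add up to at most $t/E^2$. This is a contradiction, so $i^*<m\le q$.

By \eqref{shift} and Lemma \ref{line},
\[
|\phi_{i^*}(x)|\ge\eta^t\max_{i<t}|\phi_i(x)|\ge\eta^tK^{-1}|f(x,y^\circ)|\ge2^{-t^{14}}\|f\| .
\]
Thus the branch has type $(q,2^{-t^{14}})$, and \eqref{Gq} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Any $t$ points lie on a curve of degree $\lceil\sqrt{2t}\rceil$. So it suffices to prove b) for $q\le\lceil\sqrt{2t}\rceil$. Subtracting small generic constants from $f$ and $g$, which increases $t$ and $q$ by one, we reduce to counting non-degenerate zeros. We may assume $f\not\equiv0$.

Fix a point of the unit ball and translate it to the origin. Normalize $f$ and choose unitary coordinates so that $\max_{|z|\le1}|f|=1$ is attained on the $y$-axis. By Lemma \ref{line}, $\|f\|\le t^{3t}$. By Cartan's minimum modulus estimate \cite[Lecture 11]{Le}, there is $r_0\in[1,2]$ with $|f(0,y)|\ge t^{-Ct}$ for $|y|=r_0$. Hence, for some $\varrho=t^{-O(t)}$, the function $f$ has no zero with $|x|\le3\varrho$ and $|y|=r_0$. Replace $x$ by $x/\varrho$. Since $t^{O(t)}$ balls of radius $\varrho$ cover the unit ball, it is enough to count the zeros with $|x|\le1$ and $|y|<r_0$.

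In $\D(0,3)\times\D(0,r_0)$ the curve $f=0$ is a branched covering of $\D(0,3)$. It has $O(t\log t)$ sheets, by Jensen's formula. Let $\Gamma$ be the union of its components on which $f_1g\not\equiv0$. It contains all the non-degenerate common zeros. The function
\[
\mathcal N(x)=\prod_{(x,y)\in\Gamma}g(x,y),
\]
defined outside the branch points, extends holomorphically to $\D(0,3)$ and is not identically zero. Its order at $x$ is at least the number of non-degenerate common zeros above $x$.

By Lemma \ref{khov}, the zeros of $f_1g$ on $\Gamma$ lie above a set $\Sigma$ of at most $K$ points. Choose $x_0\in\D(0,1/4)$ and a circle $|x|=r_1\in[2,5/2]$, both at distance at least $K^{-2}$ from $\Sigma$. By Lemma \ref{detour}, $x_0$ is joined to each point of the circle by a $K^{-11}$-path whose tube avoids $\Sigma$. Applying Proposition \ref{curved} to each sheet, we obtain
\[
\max_{|x|=r_1}\log|\mathcal N(x)|-\log|\mathcal N(x_0)|\le2^{O(qt\log^3t)} .
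\]
Jensen's formula bounds the number of zeros of $\mathcal N$ in $|x|\le1$ by a constant times this quantity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For a), cover the ball by balls of radius $1/\Omega$, translate and rescale.

For b), pass to logarithmic coordinates with origin at one of the zeros, and divide by $m_1$. The equations become exponential sums with real frequencies, and the zeros in question satisfy $\max_j|a_j\cdot z|\le2H$. The left side is a norm on $\mathbb R^2$, since there is a non-degenerate zero. By John's theorem, after a real linear change of coordinates it lies between $|z|/\sqrt2$ and $|z|$. Then $|a_j|\le1$, and the zeros lie in a real disc of radius $3H$, which is covered by $O(H^2)$ unit balls.
\end{proof}

\section{Appendix: an effective gradient inequality}\label{sec:app}

We use quantifier elimination in the following form \cite[Theorem 14.16]{BPR}. Consider a formula with one block of $k$ quantified real variables and at most two free variables. Suppose that the number, the degrees and the bit sizes of its integer polynomials are at most $\sigma$. Then it is equivalent to a quantifier-free formula in which these three quantities are $\sigma^{O(k)}$.

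\begin{proof}[Proof of Lemma \ref{loj}]
We first work on the set where $Q\ne0$, $|B|\le1$ and $A\ne0$. At a point of this set, let
\[
\varepsilon^2=\min_v\bigl(|\partial_vB|^2+|\partial_vA-A|^2/|A|^2\bigr),\qquad 0\le\varepsilon\le1 .
\]
Let $\mathcal E\subset\mathbb R^2$ be the set of all the pairs $(|A|,\varepsilon)$. The minimum is that of a least squares problem, so it is characterized by the normal equations for $v$. Thus $\mathcal E$ is defined by an \emph{existential} formula in $O(N)$ real variables. Hence it has a quantifier-free description of size $\sigma^{O(N)}$.

We claim that $\varepsilon\to0$ as $s\to0$ with $(s,\varepsilon)\in\mathcal E$. Otherwise there is a semi-algebraic arc $\pi(s)$, possibly unbounded, on which $|A|=s$ and $\varepsilon$ is bounded away from zero. The functions $B(\pi(s))$ and $A(\pi(s))/s$ are bounded Puiseux series, so $s$ times their derivatives tend to zero. The vector $v=s\pi'(s)$ then shows that $\varepsilon\to0$, a contradiction.

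For small $s$, the upper boundary of $\mathcal E$, if there is one, lies on a curve of degree $\sigma^{O(N)}$. So there is an integer $n=\sigma^{O(N)}$ such that $\varepsilon^n\le s$ on $\mathcal E$ for all small $s$. The set of $s>0$ for which this fails is again described by polynomials of degree and bit size $\sigma^{O(N)}$. If it is non-empty, its infimum is a positive root of one of them. By Cauchy's bound, that root exceeds $e^{-\Delta}$ for some $\Delta=\sigma^{O(N)}$, $\Delta\ge n$. Thus $\varepsilon\le|A|^{1/\Delta}$ whenever $|A|\le e^{-\Delta}$.

For general $M$, add a variable $\kappa$, and apply this to $A$ and $(\kappa,\kappa B)$ at $\kappa=1/(2M)$. We obtain a vector $(v,\dot\kappa)$ for which $|\partial_vA-A|/|A|$, $|\dot\kappa|$ and $|\dot\kappa B+\kappa\partial_vB|$ are at most $|A|^{1/\Delta}$. Hence $|\partial_vB|\le2M(1+M)|A|^{1/\Delta}\le M^4|A|^{1/\Delta}$.
\end{proof}

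\end{document}
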